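\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\Ib}{\overline{I}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}{Setup}
\numberwithin{equation}{section}

\begin{document}

\title[The constant in the algebraic Green--Griffiths--Lang conjecture]{The constant in the algebraic Green--Griffiths--Lang conjecture for very general unions of hypersurfaces}
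\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\subset\PP^n$ be a very general union of $k$ hypersurfaces of total degree $d$. For curves $f$ outside a proper closed subset, we bound $2g-2+|f^{-1}(D)|$ below by a multiple of the degree. For fixed $k$ and $\log n\ll d-n\ll n$ our coefficient is $(1-o(1))(d-n-1)$, which is asymptotically optimal. For pairs of total degree $2n$, where Ascher, Turchet and Yeong obtained the coefficient $1$, we obtain $n/4-O(\sqrt n)$. For $n\geq3$ we also extend their theorem to any number of components, with a coefficient of order at least $\sqrt n$. Finally, we show that the coefficient $d-n-1-\varepsilon$ fails in general.
\end{abstract}

\maketitle

\section{Introduction}

A variety of log general type is expected to contain few curves whose genus and number of points at infinity are small compared with their degree. This is the algebraic side of the logarithmic Green--Griffiths--Lang conjecture. For a divisor $D$ on a variety $X$ and a nonconstant map $f\colon Y\to X$ from a smooth projective curve with $f(Y)\not\subset D$, put
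\[
\chi(f)=2g(Y)-2+|f^{-1}(D)|.
\]

\begin{definition}
An snc pair $(X,D)$ is \emph{algebraically hyperbolic modulo} a closed subset $Z\subsetneq X$ if there are an ample divisor $H$ and $\varepsilon>0$ such that $\chi(f)\geq\varepsilon\deg f^*H$ whenever $f(Y)\not\subset Z\cup D$.
\end{definition}

\begin{conjecture}\label{conj}
Every pair of log general type is algebraically hyperbolic modulo some $Z\subsetneq X$.
\end{conjecture}

We study how large $\varepsilon$ can be when $X=\PP^n$, $H$ is a hyperplane and $\deg D=d\geq n+2$. It cannot exceed the log canonical degree $d-n-1$. Indeed, let $F$ be an equation of $D$ and let $p\notin D$. The $n$ polars $F,\partial_pF,\dots,\partial_p^{n-1}F$ have a common zero, and the line joining it to $p$ meets $D$ in at most $d-n+1$ points. Vojta's conjectures suggest that this upper bound is close to the truth.

For divisors with at least $n+1$ components, Conjecture~\ref{conj} was studied in \cite{CZ,GNSW}, following the case of hyperplanes \cite{BM,Vol}. For very general $D$, the coefficient $d-2n$ holds with $Z=\emptyset$ \cite{Chen,PR}. Degree $2n$ was treated by Chen, Riedl and Yeong \cite{CRY} for one component, and by Ascher, Turchet and Yeong \cite{ATY} for two, with coefficient $1$ for $n\geq3$ and $1/2$ for $n=2$. Abe \cite{Abe} has a height inequality with coefficient $1$ for very general smooth divisors of degree $d>(3n+3)/2$ over a function field; see \cite{CoR} for the compact case. A Vojta-type inequality for arbitrary pairs has recently been announced by OpenAI. We know it only through \cite{GHX}, where it is applied to surfaces, and we do not use it.

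Our main result gives a coefficient of the same order as $d-n-1$. Throughout, $D=D_1+\dots+D_k$ and
\[
d_i=\deg D_i,\qquad d=\sum d_i,\qquad \sigma=\sum d_i^2,\qquad
\theta=\frac{\sigma}{\sigma+2\bigl(d^2-(n+1)^2\bigr)}.
\]

\begin{introthm}\label{thm1}
For each $k\geq1$ there is a constant $A_k$ with the following property. Let $n\geq2$, and let $D\subset\PP^n$ be a very general union of $k$ hypersurfaces of total degree $d\geq n+2$. There is a closed subset $Z\subsetneq\PP^n$ such that every $f$ with $f(Y)\not\subset Z\cup D$ satisfies
\[
\chi(f)\geq\Bigl(\theta\,(d-n-1)-A_k\bigl(\sqrt{d-n}+\log d\bigr)\Bigr)\deg f^*H .
\]
\end{introthm}

Since $\sigma\geq d^2/k$, we have $\theta>1/(2k+1)$ and $1-\theta\leq4k(d-n)/d$. For fixed $k$, the coefficient is therefore positive as soon as $d-n$ exceeds a constant multiple of $\log n$. It is $(1-o(1))(d-n-1)$ when $(d-n)/\log n\to\infty$ and $d/n\to1$. In the setting of \cite{ATY}, where $k=2$ and $d=2n$, it is at least $n/4-O(\sqrt n)$.

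The next theorem is uniform in $k$. It contains the case $n\geq3$ of the theorem of \cite{ATY}, together with the extension to more components anticipated there.

\begin{introthm}\label{thm2}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $n\geq3$, and let $D\subset\PP^n$ be a very general union of any number of hypersurfaces, of total degree $d\geq2n$. There is a closed subset $Z\subsetneq\PP^n$ such that every $f$ with $f(Y)\not\subset Z\cup D$ satisfies
\[
\chi(f)\geq\max\{1,\varepsilon_0\sqrt\sigma\}\deg f^*H .
\]
\end{introthm}

One would like to have the coefficient $d-n-1-\varepsilon$ for all very general unions. This is false.

\begin{introthm}\label{thm3}
Let $n$ be sufficiently large, and let $D\subset\PP^n$ be a reduced divisor of degree $d$ containing $n+2$ hyperplanes in general position. Then the maps $f$ with
\[
\chi(f)\leq\Bigl(d-n-2+\frac5n\Bigr)\deg f^*H
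\]
have Zariski dense union of images.
\end{introthm}

Taking $d=n+2$, we see that an inequality $\chi(f)\geq\varepsilon\deg f^*(K_X+D)$ for all $n$-dimensional pairs requires $\varepsilon\leq5/n$. Theorem~\ref{thm1} thus cannot follow from such an inequality. A similar phenomenon on Shimura varieties was found in \cite{ACG}.

We do not determine the optimal coefficient for pairs of total degree $2n$: asymptotically, a factor of at most $4$ separates our lower bound from the upper bound. We also do not improve the case $n=2$ of \cite{ATY}, and Theorem~\ref{thm1} says nothing when $d-n$ is small compared with $\log n$.

\subsection{Sketch of proof}
We start from the variational method, as used in \cite{Voi,CR,CRY,ATY}. There a very negative normal sheaf produces an \emph{associated line} through each point of the curve. We show that a much milder negativity produces an \emph{associated curve} (\S\ref{sec:assoc}). Let $h$ be the degree of the surface swept out by the associated curves. Deforming $D$ gives roughly $\chi(f)\geq\sigma h/2$ (\S\ref{sec:large}). The Milnor--Wood inequality on this surface gives roughly
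\[
\chi(f)\geq(d-n-1)\deg f^*H-\bigl(d^2-(n+1)^2\bigr)h
\]
(\S\ref{sec:small}). This second bound is a height inequality for a family of curves, of the kind proved by Yamanoi \cite{Yam}, with an explicit error term. Its topological input is known from the study of sections of Lefschetz fibrations \cite{Smith}. Eliminating $h$ proves Theorem~\ref{thm1}. Theorem~\ref{thm2} uses the same two bounds for lines, and Theorem~\ref{thm3} uses modular units.

\section{Preliminaries}

This section defines the exceptional set, relates normal sheaves to kernel bundles, and collects the facts on hyperplane sections needed later.

We work over $\CC$. The degree of a coherent sheaf on a curve includes the length of its torsion, and quotients may have torsion. We abbreviate Harder--Narasimhan to HN. Three elementary facts will be used freely.
\begin{itemize}
\item Lower bounds for degrees of quotients add along a filtration.
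\item Such bounds pass from $\mathcal E'$ to $\mathcal E$ along a generically surjective map $\mathcal E'\to\mathcal E$.
\item If $\mathcal E$ is a subsheaf of a trivial bundle, its quotients have degree at least $\deg\mathcal E$.
\end{itemize}

\subsection{Log normal sheaves}
Let $D\subset\PP^n$ be snc. Write $m=d-n-1$, $e=\deg f^*H$ and $\chi=\chi(f)$. Note that $\chi\geq-1\geq-e$. The \emph{log normal sheaf} $N$ of $f$ is the cokernel of $T_Y(-\log f^{-1}D)\to f^*T_{\PP^n}(-\log D)$. It has rank $n-1$ and degree $\chi-me$.

For $\delta\geq1$, let $Z_\delta$ be the closure of the union of all integral curves $C\not\subset D$ of degree at most $\delta$ whose normalizations satisfy $\chi<m\deg C$.

\begin{lemma}\label{lem:Z}
We have $Z_\delta\neq\PP^n$.
\end{lemma}

\begin{proof}
These curves form finitely many families, each with a simultaneous normalization on which the reduced preimage of $D$ is \'etale over the base. If one family dominated $\PP^n$, the log normal sheaf of its general member would be generically generated by sections. It would then have nonnegative degree, a contradiction.
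\end{proof}

\subsection{Construction of families}\label{sec:fam}
Put $S_j=H^0(\PP^n,\OO(j))$ and $\bS=\bigoplus_iS_{d_i}$. On $Y$, consider the kernel bundles
\[
M_j=\ker\bigl(S_j\otimes\OO_Y\to f^*\OO(j)\bigr),\qquad M=\bigoplus_iM_{d_i}.
\]
Let $U\subset M_1$ be a subbundle of corank $\rho$ and degree $-b$. It defines a lift of $f$ to the variety $\mathrm{Fl}$ of pointed $\rho$-planes in $\PP^n$. Let $N_U$ be the log normal sheaf of this lift with respect to the preimage of $D$. Thus $N_0=N$. The relative tangent bundle of $\mathrm{Fl}\to\PP^n$ pulls back to $\operatorname{Hom}(U,M_1/U)$, which has degree $nb-(n-\rho)e$. Hence
\begin{equation}\label{eq:lift}
\chi=\deg N_U+(d-\rho-1)e-nb,\qquad \rank N_U\leq(\rho+1)n .
\end{equation}

\begin{proposition}[cf.\ {\cite[\S2]{ATY}}]\label{prop:var}
Let $D$ be very general, let $f$ be birational onto its image, and let $U$ be a step of the HN filtration of $M_1$. Then $N_U$ is a quotient of the direct sum of $M$ and a trivial bundle.
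\end{proposition}

\begin{proof}
Consider the pairs formed by an equation $F=(F_i)\in\bS$ of an snc divisor and an integral curve not contained in that divisor. The connected group $GL_{n+1}\times(\CC^*)^k$ acts on them. By noetherian induction on Hilbert schemes, they split into countably many smooth, irreducible, invariant strata $B$ such that:
\begin{itemize}
\item the normalizations form a smooth family $\yY\to B$;
\item the reduced preimage of the universal divisor is \'etale over $B$;
\item the HN filtrations of $M_1$ fit into a filtration by subbundles on $\yY$;
\item the map $B\to\bS$ is either smooth or not dominant.
\end{itemize}
We take $D$ outside the images of the nondominant strata.

The action lifts to $\yY$, and it preserves the HN filtration by uniqueness. So $U$ defines an equivariant map $\yY\to\mathrm{Fl}\times B$, whose log normal sheaf restricts to $N_U$. The vector fields of the action are logarithmic and generate $T_{\mathrm{Fl}}$. Therefore the log vector fields on $\mathrm{Fl}\times B$ with zero component along $\mathrm{Fl}$ surject onto this normal sheaf. Such a field is a local section of the pullback of $T_B$ whose image $(P_i)$ in $\bS\otimes\OO$ satisfies $P_i(p)\in(F_i(p))$ for all $i$, where $p$ is the universal point. On $Y$ these fields form the bundle
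\[
(T_{B/\bS}\otimes\OO_Y)\oplus\bigoplus_i(M_{d_i}\oplus\OO_YF_i).\qedhere
\]
\end{proof}

By Riemann--Hurwitz, passing to a cover of $Y$ does not decrease $\chi/e$. It is therefore enough to prove Theorems~\ref{thm1} and~\ref{thm2} in the following situation.

\begin{setup}\label{setup}
The divisor $D$ is very general, and $f\colon Y\to\PP^n$ is birational onto its image, which is not contained in $D$. We put $\Bbbk=\CC(Y)$ and regard $f$ as a point $p\in\PP^n(\Bbbk)$.
\end{setup}

\subsection{Kernel bundles and hyperplane sections}
Let $H=\{x=0\}$ be a general hyperplane, and put $\Sb_j=S_j/xS_{j-1}$. By the snake lemma,
\[
\Mb_j:=M_j/xM_{j-1}=\ker\bigl(\Sb_j\otimes\OO_Y\to f^*\OO(j)|_{f^*H}\bigr).
\]
So $M$ has a filtration with graded pieces $\Mb_j$, one for each pair $(i,j)$ with $1\leq j\leq d_i$.

\begin{lemma}\label{lem:Mbar}
Every quotient of $\Mb_j$ has degree at least $-e$. Moreover, there is an injection $M_1=\Mb_1\to\Mb_j$ whose cokernel is a trivial bundle.
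\end{lemma}

\begin{proof}
The sheaf $\Mb_j$ has colength $e$ in a trivial bundle. For the injection, multiply by $z^{j-1}$, where $z$ is a linear form with no zero on $f(Y)\cap H$. The cokernel is $(\Sb_j/z^{j-1}\Sb_1)\otimes\OO_Y$.
\end{proof}

In particular $\deg N\geq-(n-1)e$, which recovers the known bound
\begin{equation}\label{eq:chen}
\chi\geq(d-2n)e .
\end{equation}

We need the following results over a field of characteristic zero. For the first three, see \cite{Green}. In them, $W$ is a space of forms of degree $j$, of codimension $a$.
\begin{itemize}
\item (Macaulay) If $a\leq j$, then $S_1W$ has codimension at most $a$.
\item (Gotzmann) If $a\leq j$ and $S_1W$ has codimension exactly $a$, then $W$ is the degree $j$ part of the ideal of a finite scheme of length $a$.
\item (Green) If $a<\binom{j+2}2$, then the restriction of $W$ to a general hyperplane has codimension at most $j$.
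\item (Conca--Herzog \cite{CH}) A product of $c$ ideals generated by linear forms has regularity $c$. In particular, the product of the ideals of $c$ distinct points agrees with their intersection in degrees $\geq c$.
\end{itemize}

\section{Proof of Theorem~\ref{thm1}}

We work in Setup~\ref{setup}. We first construct associated curves, then prove two lower bounds for $\chi$ in their presence, and finally combine the bounds.

\subsection{Associated curves}\label{sec:assoc}
Let $C\subset\PP^n_\Bbbk$ be an integral curve of degree $c$, with closure $\cC\subset\PP^n\times Y$. Its \emph{height} is $h=H^2\cdot\cC$. If $h=0$, then $\cC$ is a product. If $h>0$, then $\cC\cap H$ is irreducible for general $H$, by Bertini's theorem.

\begin{definition}
We call $C$ an \emph{associated curve} of $f$ if $p\in C$ and $2ch<e$.
\end{definition}

\begin{proposition}\label{prop:exist}
For every integer $t\geq1$, one of the following holds.
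\begin{enumerate}
\item For all $j\geq18t$, the HN slopes of $\Mb_j$ are greater than $-e/t$.
\item There is an associated curve with $c\leq2t$ and $h\leq e/(16t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I_j\subset M_j$ and $\Ib_j\subset\Mb_j$ be the HN steps collecting the slopes greater than $-e/t$. Their coranks are at most $jt$ and $t$ respectively. For slope reasons, $I_j$ maps into $\Ib_j$, and $\Sb_1\Ib_j\subset\Ib_{j+1}$.

Let $V\subset\PP^n_\Bbbk$ be the scheme defined by $I_{2t}$. This space of forms has codimension at most $2t^2+1<\binom{2t+2}2$. By the theorems of Green and Macaulay, $V\cap H$ is finite of length at most $2t$. So $\dim V\leq1$, and every integral curve in $V$ has degree at most $2t$. Since $V$ does not depend on $H$, we may assume that $H$ contains no component of $V$. We may also assume that $H$ avoids the finitely many points at which the graph of $f$ meets the closure of a component of $V$ not containing $p$.

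Suppose that (1) fails. Multiplication $\Sb_1\otimes\Mb_j\to\Mb_{j+1}$ is generically surjective, so the corank of $\Ib_j$ lies between $1$ and $t$ for all $j\leq18t$. By Macaulay's theorem it is nonincreasing for $j\geq t$. Hence it takes the same value at $j$ and $j+1$ for some $j$ with $17t\leq j<18t$. By Gotzmann's theorem, $\Ib_j$ is generically the space of all forms of degree $j$ vanishing on a finite scheme of length at most $t$. This scheme lies in $V\cap H$. Let $\pi\colon\Xi\to Y$ be its flat closure, and put $R_l=\pi_*\OO_\Xi(l)$.

The image of $\Mb_j$ in $R_j$ is $\Mb_j/\Ib_j$. It has negative degree and colength at most $e$, so $\deg R_j<e$. On the other hand $R_t$ is globally generated, and $\deg R_{l+1}=\deg R_l+H\cdot\Xi$. Therefore
\[
H\cdot\Xi<\frac e{j-t}\leq\frac e{16t}.
\]

If $\Xi$ were disjoint from the graph of $f$, then $\Mb_j\to R_j$ would be surjective, since a scheme of length at most $t+1$ imposes independent conditions in degree $j$. This is impossible because $\deg R_j\geq0$. So some component of $\Xi$ meets the graph. By the choice of $H$, it is a component of $\cC\cap H$ for an integral curve $C\subset V$ through $p$. Either $h=0$, or $\cC\cap H$ is irreducible and $h\leq H\cdot\Xi$. In both cases (2) holds.
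\end{proof}

From now on $C$ denotes an associated curve, and $\Gamma=\cC\cap H$ for a general $H$. The curve $\Gamma$ is reduced and finite of degree $c$ over $Y$, and $H\cdot\Gamma=h$.

\begin{lemma}\label{lem:disc}
The normalization of $\Gamma$ has ramification degree at most $2(c-1)h$ over $Y$. The point $p$ is smooth on $C$, and hence $C$ is geometrically integral.
\end{lemma}

\begin{proof}
A general projection maps $\Gamma$ birationally onto a divisor in $\PP^1\times Y$. This divisor is defined by a binary form of degree $c$ with coefficients in a line bundle of degree $h$. Its discriminant has degree $2(c-1)h$, which gives the first claim. If $p$ were singular on $C$, the discriminant would vanish at each of the $e$ points of $f^{-1}(H)$, contradicting $2ch<e$.
\end{proof}

\subsection{Associated curves of large height}\label{sec:large}
The following proposition forces $\chi$ to grow with $h$. Its second inequality will be used to control the genus of $C$.

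\begin{proposition}\label{prop:large}
If $C$ spans a linear space of dimension $s$, then
\begin{align}
\chi&\geq\sum_{i=1}^k\sum_{j=1}^{d_i}\min\{e,(j-c+2)h\}-n(c+2)h-(c+1)e,\label{eq:I}\\
\chi&\geq\Bigl(d-\frac{(s+1)n}c-(2k+2)c\Bigr)e-n(c+1)h.\label{eq:I'}
\end{align}
\end{proposition}

We deduce it from an estimate for the graded pieces of $M$.

\begin{lemma}\label{lem:quot}
A quotient of $\Mb_j$ of rank $u$ has degree at least
\[
-uh-e+\min\{e,(j-c+2)h\}.
\]
If $j\geq2c$, its degree is also at least $-ue/c$.
\end{lemma}

\begin{proof}
The case $u=0$ is clear, and the case $u\geq1$, $j<c$ follows from Lemma~\ref{lem:Mbar}. Let $j\geq c$. Pass to a Galois cover of $Y$ over which $\Gamma$ splits into sections $P_1,\dots,P_c$, and divide all degrees by the degree of the cover. Since $p$ is smooth on $C$ and $H$ is general, $\Gamma$ is \'etale over $Y$ where it meets the graph of $f$. Thus $f^*H=\sum B_i$, where $f$ agrees with $P_i$ on the divisor $B_i$. We have
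\[
\deg P_i^*\OO(1)=h/c,\qquad \deg B_i=e/c .
\]
For $h>0$ this holds because the Galois group permutes the $P_i$ transitively. For $h=0$ the $P_i$ are constant, and $f$ has degree $e/c$ onto a fixed curve.

Let $E_i\subset\Sb_1\otimes\OO$ be the bundle of linear forms vanishing on $P_i$. Its twist by $P_i^*\OO(1)$ is globally generated. Let $\mathcal J\subset\Mb_j$ consist of the forms vanishing on every $P_i$. By the theorem of Conca and Herzog, $E_1\otimes\dots\otimes E_c\otimes\Sb_{j-c}\to\mathcal J$ is generically surjective. So the slopes of $\mathcal J$ are at least $-h$.

The sheaf $\Mb_j/\mathcal J$ embeds in $\bigoplus P_i^*\OO(j)$. Let $\Lambda_i$ be the image of $\bigotimes_{l\neq i}E_l\otimes\Sb_{j-c+1}$ in $P_i^*\OO(j)$. Each factor $E_l$ contributes at least $-h/c$ to its degree, so $\deg\Lambda_i\geq(j-2c+2)h/c$. A form coming from this product vanishes on $P_l$ for $l\neq i$. It therefore lies in $\Mb_j$ as soon as its value on $P_i$ vanishes along $B_i$. Hence $\Mb_j/\mathcal J$ contains $\bigoplus\Lambda_i(-B_i)$ as a subsheaf of full rank.

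It follows that, for some $u'\leq\min\{u,c\}$, the given quotient has degree at least
\[
-(u-u')h+u'\,\frac{(j-2c+2)h-e}c=-uh+\frac{u'}c\bigl((j-c+2)h-e\bigr).
\]
The right side gives the first bound. The left side gives the second, as $h\leq e/c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Let $U_C\subset M_1$ be the subbundle of linear forms vanishing on $C$. It has corank $s\leq c$. The form $x$ is a nowhere vanishing section of $\mathcal E=(S_1\otimes\OO)/U_C$. Since the $P_i$ span the hyperplane section of the span of $C$, the bundle $\mathcal E/x$ embeds in the sum of $s$ of the line bundles $P_i^*\OO(1)$. Thus $\deg U_C\geq-h$, and the slopes of $U_C$ are at least $-h$.

Let $U\supset U_C$ be the HN step of $M_1$ collecting the slopes $\geq-h$. In the notation of \eqref{eq:lift} we have $\rho\leq s$ and $b\leq(1+s-\rho)h$. Hence
\[
nb+h\rank N_U\leq n(c+2)h .
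\]
Now filter $N_U$ by means of Proposition~\ref{prop:var}, and substitute in \eqref{eq:lift}. The first bound of Lemma~\ref{lem:quot} gives \eqref{eq:I}. The second bound, together with Lemma~\ref{lem:Mbar} for $j<2c$, gives \eqref{eq:I'}.
\end{proof}

\subsection{Associated curves of small height}\label{sec:small}
Our second bound is strongest when $h$ is small. Let $\gamma$ be the geometric genus of $C$, and put $\beta=1+\gamma/c$. All implied constants in this subsection are absolute.

\begin{proposition}\label{prop:small}
Let $G$ be a reduced divisor of degree $r$ on the normalization of $C$, lying over a subdivisor of $D$ of degree $\delta$. Put $a=(2\gamma-2+r)/c$. Then
\begin{equation}\label{eq:II}
\chi\geq a\bigl(e-(2\delta-a+3c)h\bigr)-O\bigl(\beta(e+\delta h)\bigr).
\end{equation}
\end{proposition}

Two lemmas precede the proof. Let $\pi\colon\Sigma\to Y$ be the minimal resolution of the normalization of $\cC$. Let $\omega$ be its relative canonical class and $L$ the pullback of $H$. By Lemma~\ref{lem:disc}, $p$ lifts to a section of $\pi$. We have $L^2=h$ and $L\cdot p=e$.

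\begin{lemma}\label{lem:surf}
We have $|\omega\cdot L|\leq2ch$, $\omega^2\geq-12ch$ and $\omega\cdot p\geq-2e$. The number of singular fibres of $\pi$ is $O(\beta ch)$.
\end{lemma}

\begin{proof}
The class $\omega+2L$ is effective, since it has the sections $x_0\,dx_1-x_1\,dx_0$. Suppose that it is negative on an integral curve $T$. Then $T^2<0$ and $\omega\cdot T<0$. Horizontal curves satisfy $(\omega+T)\cdot T\geq0$, so $T$ is a vertical $(-1)$-curve. By minimality $L\cdot T\geq1$, a contradiction. Thus $\omega+2L$ is nef.

A general member $\widetilde\Gamma$ of $|L|$ cut out by a hyperplane is the normalization of $\Gamma$. So $(\omega+L)\cdot L\leq2(c-1)h$ by Lemma~\ref{lem:disc}. The three inequalities follow.

For the last claim we may assume $h>0$, as otherwise $\Sigma$ is a product. Filter $\pi_*\omega$ by the sheaves $\pi_*\omega(-j\widetilde\Gamma)$. There are at most $2\beta$ nonzero graded pieces, and each embeds in $\pi_*(\omega|_{\widetilde\Gamma})$. As $\widetilde\Gamma$ is irreducible, this bundle of rank $c$ has slopes at most $\omega\cdot L/c$. Hence $\deg\pi_*\omega\leq4\beta ch$.

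By Noether's formula, the jumps in the Euler characteristics of the fibres add up to $12\deg\pi_*\omega-\omega^2=O(\beta ch)$. The jumps are nonnegative, and they are positive at singular fibres which are not multiple \cite[III.11]{BHPV}. Each multiple fibre forces $\widetilde\Gamma\to Y$ to ramify, so there are at most $2ch$ of those.
\end{proof}

Consider a smooth family of projective curves over a smooth affine curve $Y^\circ$, with an \'etale multisection $G'$ of degree at least $3$ and a section $p$ disjoint from $G'$. Over the completion of some finite cover, it extends to a family of stable pointed curves. Let $\psi$ be the number $-p^2$ on that family, divided by the degree of the cover. It does not depend on the cover.

\begin{lemma}[Milnor--Wood; cf.\ \cite{Smith}]\label{lem:MW}
If $Y^\circ$ has genus $g$ and $s$ punctures, then $\psi\leq(2g-2+s)+1$.
\end{lemma}

\begin{proof}
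Both $\psi$ and $2g-2+s$ are multiplicative in \'etale covers of $Y^\circ$. After splitting $G'$ and adding a level $3$ structure, we may thus assume that the family has stable reduction. Trivialize the normal bundle of $p$ topologically, over the completed base minus one puncture. The monodromy then lies in the mapping class group of the fibre, punctured at $G'$ and with a marked tangent vector at $p$. Let $T$ be the Dehn twist about $p$. Each local monodromy is a multitwist about the vanishing cycles, multiplied by $T^{\pm\psi}$ at the chosen puncture.

This group acts on $\RR$, the universal cover of the circle at infinity of the punctured fibre, and $T$ acts as the unit translation \cite[\S5.5.4]{FM}. By stability, the component of $p$ in the complement of the vanishing cycles contains a loop which is nontrivial in the punctured fibre. Its lift gives a ray from $p$ to infinity fixed by the multitwist. So each multitwist has translation number $0$.

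The translation number is a conjugation-invariant homogeneous quasimorphism of defect at most $1$ \cite{Wood}. Write each commutator in the surface relation as a product of two elements with opposite translation numbers. Then $T^{\mp\psi}$ is a product of $2g+s$ elements whose translation numbers sum to zero. Hence $|\psi|\leq2g+s-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Choose general hyperplanes $H_1,H_2,H_3$, and put $D'=D+H_1+H_2+H_3$. Let $G'$ be the closure of the sum of $G$ and the three hyperplane sections of $C$. Then $0\leq G'\cdot L\leq(\delta+3)h$, because $L$ is nef.

Choose a finite cover $Y'\to Y$ over which $G'$ splits into sections $x_i$ and the normalization of $C$ extends to a family of stable maps. Let $\Sigma'$ be the minimal resolution of that family. It has reduced nodal fibres, and it is the surface $\Sigma$ constructed over $Y'$. Intersection numbers below are taken on $\Sigma'$ and divided by $\deg(Y'/Y)$. They satisfy the three inequalities of Lemma~\ref{lem:surf}.

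\emph{Step 1: computing $\psi$.} Blow up the points lying on two of the sections $p,x_i$ until all these sections are disjoint. Every rational component of a fibre then has at least two special points other than $p$:
\begin{itemize}
\item a component of positive degree meets $H_1,H_2,H_3$, which have no common point on $\cC$;
\item a contracted component of $\Sigma'$ has at least two nodal branches;
\item a new exceptional curve has a node towards the older components, and another special point towards some $x_i$.
\end{itemize}
So stabilization is an isomorphism near $p$, and
\[
\psi=\omega\cdot p+\sum_{y'\in Y'}\max_i\,(x_i\cdot p)_{y'} .
\]

\emph{Step 2: applying Lemma~\ref{lem:MW}.} For $y\in Y$, let $\Delta_y$ be the part of $\sum_{i\neq j}x_i\cdot x_j$ lying over $y$. By adjunction, $\sum_y\Delta_y=(\omega+G')\cdot G'$. If $x_{i_0}$ has the highest contact with $p$ at $y'$, then $(x_i\cdot p)_{y'}\leq(x_i\cdot x_{i_0})_{y'}$ for $i\neq i_0$. Since $p$ meets $G'$ only over $f^{-1}(D')$, we obtain
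\[
\psi\geq(\omega+G')\cdot p-\sum_{y\in f^{-1}(D')}\Delta_y .
\]
Let $Y^\circ$ be obtained by removing $f^{-1}(D')$, the points under singular fibres of $\Sigma$, and the remaining points over which $G'$ is not \'etale. At a point of the last kind, $\Delta_y$ is the order of the discriminant of $G'\to Y$, so $\Delta_y\geq1$. Lemmas~\ref{lem:surf} and~\ref{lem:MW}, with $ch\leq e$, give
\[
\psi\leq\chi+O(\beta e)+\sum_{y\notin f^{-1}(D')}\Delta_y .
\]
Therefore
\begin{equation}\label{eq:pre}
\chi\geq(\omega+G')\cdot(p-G')-O(\beta e).
\end{equation}

\emph{Step 3: the Hodge index theorem.} For a divisor class $A$, let $c\,\alpha(A)$ be its degree on a general fibre, and set
\[
[A,A']=\alpha(A)\,A'\cdot L+\alpha(A')\,A\cdot L-\alpha(A)\alpha(A')h .
\]
The form $A\cdot A'-[A,A']$ is the intersection product of the components of $A$ and $A'$ orthogonal to $L$ and to a fibre. It is thus negative semidefinite. With $E=A+A'$, this implies
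\[
A\cdot A'\geq[A,A']+\tfrac14\bigl(E^2-[E,E]\bigr).
\]
Take $A=\omega+G'$ and $A'=p-G'$, so that $E=\omega+p$. Then $\alpha(A)=a+3>0$, and $\eta=\alpha(E)=(2\gamma-1)/c$ satisfies $|\eta|\leq\min\{2\beta,c\}$. By Lemma~\ref{lem:surf},
\[
E^2-[E,E]=\omega^2+\omega\cdot p-2\eta(\omega\cdot L+e)+\eta^2h\geq-O(\beta e).
\]
Moreover,
\begin{align*}
[A,A']&=(a+3)\bigl(e-2G'\cdot L+(a+3)h-\omega\cdot L-\eta h\bigr)+\eta\,(\omega+G')\cdot L\\
&\geq(a+3)\bigl(e-(2\delta-a+3+3c)h\bigr)-O\bigl(\beta(e+\delta h)\bigr)\\
&\geq a\bigl(e-(2\delta-a+3c)h\bigr)-O\bigl(\beta(e+\delta h)\bigr).
\end{align*}
Substituting in \eqref{eq:pre} finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
Here implied constants may depend on $k$.

\begin{proof}[Proof of Theorem~\ref{thm1}]
If $d\geq3n$, then $\theta\leq1/2$ and $d-2n\geq m/2$, so \eqref{eq:chen} suffices. Assume $d<3n$, and put
\[
\lambda=\sqrt m+\log d,\qquad t=\lceil d/\lambda\rceil,\qquad Z=Z_{2t}.
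\]
By Lemma~\ref{lem:Z}, $Z\neq\PP^n$. We must show $\chi\geq(\theta m-O(\lambda))e$, and we may assume $\chi<me$. Since $\chi\geq-e$, we may also assume that $m$ exceeds any given constant depending on $k$. Then $t/d$ is as small as we wish. In particular $18kt\leq n/2$. We treat the two alternatives of Proposition~\ref{prop:exist}.

\emph{Case 1: alternative (1) holds.} For $\mu\geq0$, let $\varphi(\mu)$ be the maximum of $-\deg Q-\mu\rank Q$ over all quotients $Q$ of $M_1$. It lies in $[0,e]$ and is attained by the quotient by an HN step.

Let $\mu\geq e/t$. By Lemma~\ref{lem:Mbar}, a quotient of $\Mb_j$ of rank $u$ has degree at least $-u\mu-\varphi(\mu)$. For $j\geq18t$ it has degree at least $-u\mu$. So for every HN step $U$, Proposition~\ref{prop:var} gives
\[
\deg N_U\geq-(\rho+1)n\mu-\tfrac n2\varphi(\mu).
\]
Choose $U$ computing $\varphi(\mu+e/n)=e-b-\rho(\mu+e/n)$. Then \eqref{eq:lift} becomes
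\[
\chi\geq me-n\mu-\tfrac n2\varphi(\mu)+n\varphi(\mu+e/n).
\]
Apply this to $\mu_i=e/t+ie/n$ for $0\leq i\leq l=\lceil\log_2n\rceil$, and add the inequalities with weights $2^i$. The terms involving $\varphi$ telescope to at least $-ne/2$, while the weights sum to at least $n$. Hence
\[
\chi\geq(m-n/t-l-1)e\geq(m-O(\lambda))e .
\]

\emph{Case 2: alternative (2) holds, and $h\geq e/d$.} Inequality \eqref{eq:I} implies
\begin{equation}\label{eq:conc}
\chi\geq\sum_i\sum_{j=1}^{d_i}\min\{e,jh\}-4dch-(c+1)e .
\end{equation}
The right side is a concave function of $h$. At $h=e/d$ it is at least $(\sigma/2d-O(t))e$. At $h=e/(16t)$ it is at least $(d/2-O(t))e$. Thus $\chi\geq(\sigma/2d-O(t))e$. On the other hand,
\[
\theta m\leq\frac\sigma{2(d+n)}\leq\frac{3\sigma}{8d}\leq\frac\sigma{2d}-\frac d{8k}.
\]
Since $t/d$ is small, $\chi\geq\theta me$.

\emph{Case 3: alternative (2) holds, and $h<e/d$.} Now \eqref{eq:conc} gives
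\begin{equation}\label{eq:a}
\chi\geq\tfrac12\sigma h-O(t)e .
\end{equation}

We claim that $\beta=O(\lambda)$. If $m\geq d/4$, then $\beta=O(c)=O(t)=O(\lambda)$. Suppose instead that $m<d/4$ and $\gamma>c$. Then $c\geq5$, and Clifford's theorem gives $s\leq c/2$. So \eqref{eq:I'} yields $\chi\geq(3d/10-O(t))e>me$, a contradiction. Hence $\beta\leq2$ when $m<d/4$, which proves the claim.

A general fibre of $\cC$ is an integral curve of degree at most $2t$, not contained in $Z\cup D$. Let $G$ be the full reduced preimage of $D$. By the definition of $Z$, we have $a\geq m$. Proposition~\ref{prop:small} with $\delta=d$ gives
\[
\chi\geq m\bigl(e-(2d-m+3c)h\bigr)-O(\lambda)e .
\]
Indeed, if the bracket is nonnegative we may replace $a$ by $m$ in \eqref{eq:II}, and otherwise the bound follows from $\chi\geq-e$. Since $mt/d=O(\lambda)$, the term $3mch$ is $O(\lambda)e$. Therefore
\begin{equation}\label{eq:b}
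\chi\geq me-\bigl(d^2-(n+1)^2\bigr)h-O(\lambda)e .
\end{equation}
Add \eqref{eq:a} and \eqref{eq:b} with weights $1-\theta$ and $\theta$. The terms in $h$ cancel, and $(1-\theta)t=O(mt/d)=O(\lambda)$. This completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}

We keep Setup~\ref{setup}, now with $n\geq3$ and $d\geq2n$, and we assume $f(Y)\not\subset Z_1$. Implied constants are absolute.

The bundle $M$ is a quotient of a sum of copies of $M_1$. So if the slopes of $M_1$ are at least $-e/2$, then
\[
\chi\geq\Bigl(m-\frac{n-1}2\Bigr)e\geq\frac m2e\geq\max\Bigl\{1,\frac{\sqrt\sigma}8\Bigr\}e .
\]
Otherwise, since quotients of $M_1$ have degree at least $-e$, the last HN quotient $M_1/U$ has rank one. It defines an associated line $\ell$, of height $h=-\deg U<e/2$. As $f(Y)\not\subset Z_1$, this line meets $D$ in $r\geq m+2>d/2$ distinct geometric points. We assume this situation for the rest of the section. Theorem~\ref{thm2}, with $Z=Z_\delta$, follows from Lemma~\ref{lem:Z} and the next two propositions.

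\begin{proposition}
We have $\chi\geq(\sqrt\sigma/128-O(1))e$.
\end{proposition}

\begin{proof}
We may assume $\sigma\geq16$. In \eqref{eq:I} with $c=1$, each of the $d$ summands is at least $2h$, and $3nh\leq\frac32dh$. Using $d_i\leq\sqrt\sigma$, we find
\[
\chi+2e\geq\frac14\sum_i\sum_{j=1}^{d_i}\min\{e,jh\}\geq\frac18\sum_id_i\min\{e,d_ih\}\geq\frac18\min\{\sqrt\sigma\,e,\sigma h\}.
\]
This suffices if $h\geq e/(16\sqrt\sigma)$, so suppose that $h$ is smaller.

Assign each point of $\ell\cap D$ to the first component containing it, and let $r_i$ be the number of geometric points assigned to $D_i$. Select components in decreasing order of $r_i/d_i$ until their total degree $\delta$ reaches $\sqrt\sigma$. Then $\delta\leq2\sqrt\sigma$, and the selected components carry at least $\delta r/d\geq\sqrt\sigma/2$ points. Apply Proposition~\ref{prop:small} to these points. We have $a\geq\sqrt\sigma/2-2\geq0$ and $(2\delta-a+3)h\leq e/2$. Hence $\chi\geq(\sqrt\sigma/4-O(1))e$.
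\end{proof}

The second proposition follows \cite[\S3.1]{ATY} and uses an argument of Voisin \cite{Voi}.

\begin{proposition}
There is an integer $\delta\geq1$, depending only on $n$, such that $\chi<e$ implies $f(Y)\subset Z_\delta$.
\end{proposition}

\begin{proof}
Suppose $\chi<e$. Then $d=2n$ by \eqref{eq:chen}, and $\deg N<-(n-2)e$. It is enough to bound $e$.

Let $I_\ell\subset M$ consist of the forms vanishing on $\ell$. It is generated by copies of $U$, and $M/I_\ell$ is generated by copies of $M_1/U$. Consider the joint image in $N$ of $I_\ell$ and of the trivial bundle of Proposition~\ref{prop:var}. If it had positive rank, we would get
\[
\deg N\geq-h-(n-2)(e-h)\geq-(n-2)e .
\]
So this image is torsion. The same holds for every member of the family $\yY\to B$ of \S\ref{sec:fam}. Consequently $B\to\bS$ is generically finite. Moreover, the fibre $\yY_q$ of $\yY$ over a point $q\in\PP^n$ is generically immersed in $\bS$, with normal space the fibre of $N$, and its tangent space contains $I_\ell$.

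Work near a general point of $\yY_q$. Let $x,x'$ be holomorphic families of linear forms vanishing on $\ell$, and let $P,P'\in\bigoplus S_{d_i-1}$ be general and constant. The vector fields $\xi=xP$ and $\xi'=x'P'$ are tangent to $\yY_q$, and so is their bracket $\xi(x')P'-\xi'(x)P$. Fix a linear form $z$ vanishing at $q$ but not on $\ell$. Modulo the ideal of $\ell$, both $\xi(x')$ and $\xi'(x)$ are multiples of $z$. The classes of $zP$ and $zP'$ in the normal space are independent, because $n-1\geq2$. Thus $\xi(x')$ vanishes on $\ell$. In other words, $\ell$ is constant in the directions $I_\ell$.

It follows that each component of the fibre of $\yY$ over a pointed line $(q,\ell)$ has dense image in the preimage of a subvariety $W\subset\bigoplus H^0(\ell,\OO(d_i))$. This subvariety has codimension $2n-2$, hence dimension $k+2$. It is invariant under $\operatorname{Aut}(\ell,q)$ and the $k$ scalings. Since $r\geq3$, a general orbit in $W$ also has dimension $k+2$. So $W$ is an orbit closure.

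The lift of a general curve of $\yY$ is therefore a component of the closure of the locus of pointed lines on which $(D_1,\dots,D_k)$ cuts a configuration of one fixed isomorphism type. As the type and the divisor vary, these loci form a bounded family. Hence $e$ is bounded in terms of $n$.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}

The curves in this section come from the residue theorem on the universal elliptic curve.

\begin{proof}[Proof of Theorem~\ref{thm3}]
Put $s=n+2$. The remaining components of $D$ add at most $(d-s)e$ to $\chi$. So we may assume that $\PP^n=\{\sum u_i=0\}\subset\PP^{s-1}$ and $D=\{u_1\cdots u_s=0\}$.

Let $b_1,\dots,b_s$ be distinct nonzero points with sum zero on an elliptic curve $E$. Up to a scalar, there is a unique differential with divisor $s[0]-\sum[b_i]$. Its residues define a point $u(E,b)\in\PP^n\setminus D$. Every point of $\PP^n\setminus D$ arises in this way, because the residue map of a stratum of meromorphic differentials of positive genus is surjective \cite{GT}.

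Let $T=\{v\in(\RR/\ZZ)^s:\sum v_i=0\}$, and let $l\geq7$ be prime. Choose $b\in T[l]^2$ whose $s$ entries are distinct and nonzero. It gives $s$ torsion sections over the modular curve of full level $l$. Their residues define a map $f_b\colon X(l)\to\PP^n$ which meets $D$ only at cusps. With $\nu=l(l^2-1)/2$, the index of the level $l$ subgroup in $PSL_2(\ZZ)$, we have
\[
\chi(f_b)\leq\nu/6 .
\]

We now compute the degree of $f_b$. The cusps have width $l$ and correspond to the nonzero linear forms $\xi$ on $(\ZZ/l)^2$, up to sign. At the cusp $\xi$, write $b_i=v_i\tau+v_i'$ with $v=\xi(b)$, choosing representatives with sum zero. Let $\vartheta$ be the odd Jacobi theta function. Up to a common factor,
\[
u_i=\vartheta(b_i)^s\Big/\prod_{j\neq i}\vartheta(b_i-b_j).
\]
Put $\mathbf B(y)=\{y\}^2-\{y\}+1/6$. For $(y,y')\in\RR^2\setminus\ZZ^2$, the order of $\vartheta(y\tau+y')$ in $e^{2\pi i\tau}$ is $\frac12\mathbf B(y)-\frac12y^2+\frac1{24}$. Since $\sum v_j=0$, the quadratic terms contribute the same amount to every $u_i$. Up to a common constant, $u_i$ therefore has order
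\[
o_i(v)=\frac s2\mathbf B(v_i)-\frac12\sum_j\mathbf B(v_i-v_j).
\]
Define the continuous function $w=\frac1s\sum_io_i-\min_io_i$ on $T$. Summing over the cusps shows that $\deg f_b^*H$ is $\nu$ times the average of $w(\xi(b))$ over $\xi\neq0$.

As $s\to\infty$, the coordinates of a Haar-random point of $T$ equidistribute in $\RR/\ZZ$, in probability. The function $\mathbf B$ has mean $0$ and minimum $-1/12$. Hence $\frac1s\int_Tw\to1/24$. Fix $s$ so large that $\int_Tw>s/30$.

If $b$ is uniformly distributed in $T[l]^2$, then each $\xi(b)$ is uniformly distributed in $T[l]$. The expected average of $w(\xi(b))$ thus tends to $\int_Tw$ as $l\to\infty$. The function $w$ is bounded, and the proportion of $b$ with a zero or repeated entry tends to zero. So a proportion of the $b$ bounded away from zero satisfies $\deg f_b^*H\geq\nu s/30$. For these $b$,
\[
\chi(f_b)\leq\frac5s\deg f_b^*H .
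\]

Finally, let $Z\subsetneq\PP^n$ be closed, and choose $E$ such that $u(E,\cdot)$ does not map into $Z$. The tuples with $u(E,b)\in Z$ lie in a proper closed subset of $\{\sum b_i=0\}\cong E^{s-1}$. The proportion of $l$-torsion points in this subset tends to zero. So one of the maps $f_b$ found above has image not contained in $Z$.
\end{proof}

\end{document}
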